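\documentclass[10pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\cst}{\ensuremath{\mathrm{C}^*}}
\newcommand{\cred}{\mathrm{C}^*_{\mathrm{r}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\hGG}{\widehat{\mathbb{G}}}
\newcommand{\GGmax}{\GG_{\mathrm{max}}}
\newcommand{\GGmin}{\GG_{\mathrm{min}}}
\DeclareMathOperator{\C}{C}
\DeclareMathOperator{\Pol}{Pol}

\numberwithin{equation}{section}

\begin{document}
\title{Property $(\mathrm{T})$ and the absence of exotic quantum group norms}
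\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct continuum many infinite torsion-free groups $\Gamma$ with property $(\mathrm{T})$ such that $\cst(\Gamma)=\cred(\Gamma)\oplus\CC$ and $\cred(\Gamma)$ is simple. The group algebra of such a group has exactly two \cst-norms, so a non-amenable group need not have any exotic \cst-completion. This settles the question of Kyed and So{\l}tan whether their quantum group norm $\|\cdot\|_\Pi$ can equal the minimal norm. We also determine all quantum group norms for a family of compact quantum groups whose duals are infinite and have property $(\mathrm{T})$; every finite number of exotic ones occurs. The groups are limits of quotients of hyperbolic groups by randomly labelled complete graphs.
\end{abstract}

\maketitle

\section{Introduction}

A \cst-norm on the polynomial algebra $\Pol(\GG)$ of a compact quantum group $\GG$ is a \emph{quantum group norm} if the comultiplication extends to the completion. There is a smallest and a largest such norm (\cite{BMT}), with completions $\C(\GGmin)$ and $\C(\GGmax)$, and a \cst-norm strictly between them is called \emph{exotic}. Suppose that the dual $\hGG$ is infinite and has property $(\mathrm{T})$. Kyed and So{\l}tan proved that the sum $\Pi$ of all infinite dimensional irreducible representations of $\C(\GGmax)$ defines a quantum group norm (\cite[Theorem 9.3]{KS}). Adding the counit to $\Pi$ gives another one, and there results a chain of quotient maps
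\begin{equation}\label{chain}
\C(\GGmax)\longrightarrow\C(\widetilde{\GG_\Pi})\longrightarrow\C(\GG_\Pi)\longrightarrow\C(\GGmin).
\end{equation}
The middle map is never injective, and the first one is injective exactly when $\hGG$ is minimally almost periodic. Whether the last map can be injective was left open. An argument of Valette (\cite[Proposition 9.7]{KS}) rules this out when $\hGG$ is a group with a non-amenable subgroup of infinite index.

Later work has supplied many exotic norms. Brown and Guentner \cite{BG} introduced the $\ell^p$-completions of a group algebra. These are pairwise distinct, for $2\leq p<\infty$, for non-abelian free groups (Okayasu \cite{Ok}) and for groups containing them (Wiersma \cite{Wi}; see also \cite{SW}). Brannan and Ruan \cite{BR} proved the analogous result for unimodular free quantum groups, and Gerasimova and Monod \cite{GM} found uncountably many exotic completions for certain groups without free subgroups. Every non-amenable group without property $(\mathrm{T})$ has an exotic completion (\cite[Remark 2.2]{EQ}, \cite[Section 8]{KS}). The general belief, recorded in \cite{Wi}, has been that a non-amenable group should have many of them. As far as we know, no non-amenable discrete group without one was known.

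We show that such groups exist. Our main result (Theorem \ref{main}) provides continuum many infinite torsion-free groups $\Gamma$ with property $(\mathrm{T})$ such that
\[
\cst(\Gamma)=\cred(\Gamma)\oplus\CC\quad\text{and}\quad\cred(\Gamma)\text{ is simple.}
\]
Thus every non-trivial irreducible representation of $\Gamma$ is weakly equivalent to the regular one, and for $\hGG=\Gamma$ both outer maps in \eqref{chain} are isomorphisms.

The paper is arranged as follows. In Section \ref{cliques} we add to a hyperbolic group the relations read on the cycles of some labelled complete graphs. A sum of squares then bounds the \emph{maximal} norm of certain signed sums of $n$ group elements by roughly $\sqrt{n}$. The graphs have to be almost as large as they can be without destroying the group, and the main work is to show that the quotient is still hyperbolic. Section \ref{random} treats configurations of bounded size by an entropy argument, Section \ref{polygons} contains a lemma on polygons, and Section \ref{diagrams} passes to arbitrary diagrams by means of the planar separator theorem. In Section \ref{approx} we deduce that the maximal norm of the quotient can be made nearly as small as the minimal norm of the original group, on any finite subset of the augmentation ideal. The main theorem is proved in Section \ref{norms}, where we also list all quantum group norms for a family of compact quantum groups (Theorem \ref{lattice}).

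Several ideas come from earlier work. Iterated quotients by randomly labelled graphs are due to Gromov \cite{Gr03}. The closest precedent for Sections \ref{random}--\ref{diagrams} is Ollivier's theorem \cite{Ol04} that the spectral radius determines the critical density for random quotients of a hyperbolic group. That theorem concerns independent relators and does not apply to ours, but we borrow from it the ordering of cells by multiplicity. Deriving operator inequalities from finite graphs inside the group is in the spirit of \cite{Zuk,Oz}. The entropy computation is a weighted form of Shearer's argument (\cite{CGFS}), and the use of Baire's theorem for limits of hyperbolic groups goes back to Champetier \cite{Ch}.

\subsection{Notation}

For a discrete group $\Gamma$ we write $\lambda$ for the regular and $\eps$ for the trivial representation. The reduced, universal and $\ell^2$-norms on $\CC[\Gamma]$ are denoted by $\|\cdot\|_{\min}$, $\|\cdot\|_{\max}$ and $\|\cdot\|_2$. If $\Gamma'$ is a quotient of $\Gamma$ and $a\in\CC[\Gamma]$, then $\|a\|_{\min,\Gamma'}$ and $\|a\|_{\max,\Gamma'}$ are the norms of the image of $a$ in $\CC[\Gamma']$. Representations are unitary and non-zero.

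We call a group \emph{admissible} if it is word hyperbolic and is the fundamental group of a finite aspherical complex of dimension at most $2$. Admissible groups are torsion-free.

\subsection{Some preliminary results}

Besides basic facts on amenability and property $(\mathrm{T})$ (\cite{BHV}) and on Shannon entropy, we use the following results.
\begin{enumerate}
\item[(P1)] A finitely presented group is hyperbolic if and only if it satisfies a linear isoperimetric inequality. In a torsion-free hyperbolic group, centralizers of non-trivial elements are cyclic. A non-elementary hyperbolic group has a non-abelian free subgroup (\cite{Gr87,BH}).
\item[(P2)] For a hyperbolic group with a word metric there is a polynomial $Q$ such that $\|b\|_{\min}\leq Q(R)\|b\|_2$ whenever $b$ is supported in the ball of radius $R$ (\cite{Jo,dlH88}).
\item[(P3)] If $\Gamma$ is torsion-free, non-elementary and hyperbolic, $F\subset\Gamma\setminus\{1\}$ is finite and $m\geq1$, then there are $y_1,\dotsc,y_m\in\Gamma$ with $\bigl\|\frac1m\sum_iy_igy_i^{-1}\bigr\|_{\min}\leq2/\sqrt{m}$ for all $g\in F$ (\cite[Corollary 12 and proof of Theorem 14]{dlH07}).
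\item[(P4)] Every hyperbolic group embeds quasi-isometrically in some real hyperbolic space $\HH^d$ (\cite{BS}).
\item[(P5)] For every closed rectifiable curve in $\HH^d$ there are a compact convex set $V\subset\HH^2$, possibly with empty interior, and a $1$-Lipschitz map $V\to\HH^d$ carrying the boundary curve of $V$ to the given curve and preserving arc length (\cite{Re}).
\item[(P6)] There is a constant $C_0$ such that, for every $r\geq1$, one can delete at most $C_0A/\sqrt{r}$ vertices from any planar graph with $A$ vertices so that all remaining components have at most $r$ vertices (\cite{LT}).
\item[(P7)] There is a non-trivial admissible group with property $(\mathrm{T})$. Random groups at densities strictly between $\frac13$ and $\frac12$ provide examples (\cite{Ol05,Zuk,KK}).
\end{enumerate}

\section{Labelled complete graphs and the maximal norm}\label{cliques}

The following data are fixed until the end of Section \ref{diagrams}: an admissible group $\Gamma$, an integer $M\geq1$, and a finite family of \emph{alphabets}. An alphabet is a finite set $U\subset\Gamma$ with a function $\sigma\colon U\to\{\pm1\}$ such that, writing $n=|U|$,
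\begin{equation}\label{alphabet}
\sum_{u\in U}\sigma(u)=0,\qquad\Bigl\|\sum_{u\in U}u\Bigr\|_{\min}\leq M\sqrt{n},\qquad n>(2M)^{10}.
\end{equation}
Different alphabets may have the same underlying set. We put $f_U=\sum_{u\in U}\sigma(u)u$.

Let $|\cdot|$ be the word length for a finite symmetric generating set containing all the alphabets. Let $B(t)$ be the ball of radius $t$, and choose $h\geq1$ with $|B(t)|\leq\exp(ht)$ for all $t\geq0$. Our parameter is
\[
k=W^4,\qquad W\text{ a large even integer.}
\]
Constants in $O(\cdot)$ depend only on the fixed data and the generating set.

For a word $x=(x_1,\dotsc,x_k)\in U^k$ and $0\leq i\leq k$ put
\[
x[i]=x_1^{-1}x_2x_3^{-1}\dotsm x_i^{(-1)^i}\in\Gamma,\qquad\bar{x}=x[k],\qquad\sigma(x)=\sigma(x_1)\dotsm\sigma(x_k).
\]
For an interval $I=[i,j]$ with integer endpoints put $\bar{x}_I=x[i]^{-1}x[j]$. Exactly half of the words have sign $+1$, and
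\begin{equation}\label{power}
(f_U^*f_U)^{k/2}=\sum_{x\in U^k}\sigma(x)\bar{x}.
\end{equation}

For each alphabet take $q$ disjoint complete graphs with $2D$ vertices each, where
\[
q=(2M)^{10k},\qquad D=\Bigl\lfloor\sqrt{n^k/(2q)}\Bigr\rfloor.
\]
By \eqref{alphabet} we have $D\geq1$ for large $k$. In each of these graphs give $D$ vertices the sign $\sigma(v)=1$ and the others the sign $\sigma(v)=-1$, and orient the edges arbitrarily. Let $L$ be the disjoint union of all these graphs, over all alphabets.

\begin{definition}
A \emph{labelling} assigns to the edges belonging to each alphabet $U$ pairwise distinct words $x_e\in U^k$, in such a way that
\[
\sigma(x_e)=-\sigma(u)\sigma(v)\quad\text{for an edge $e$ from $u$ to $v$.}
\]
Given a labelling, $\Gamma'$ denotes the quotient of $\Gamma$ by the normal closure of the products of the elements $\bar{x}_e^{\pm1}$ along the closed paths of $L$.
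\end{definition}

Labellings exist, because we need $qD^2\leq n^k/2$ positive and $qD(D-1)$ negative words.

\begin{proposition}\label{squares}
For every labelling and every alphabet $U$ we have $\|f_U\|_{\max,\Gamma'}\leq64M^5\sqrt{|U|}$.
\end{proposition}

\begin{proof}
By the definition of $\Gamma'$ there are elements $z_v\in\Gamma'$ with $z_u^{-1}z_v=\bar{x}_e$ for every edge $e$ from $u$ to $v$. For one of the complete graphs belonging to $U$ put $\alpha=\sum_v\sigma(v)z_v$. In $\cst(\Gamma')$ we have
\[
0\leq\alpha^*\alpha=2D-\sum_e\sigma(x_e)\bigl(\bar{x}_e+\bar{x}_e^{-1}\bigr).
\]
Add these inequalities over the $q$ graphs. The number of words not used as labels is
\[
n^k-q(2D^2-D)\leq2q(D+1)^2-q(2D^2-D)\leq7qD.
\]
Since \eqref{power} is self-adjoint, we obtain $2(f_U^*f_U)^{k/2}\leq2qD+14qD$. Therefore
\[
\|f_U\|_{\max,\Gamma'}^k\leq8qD\leq6\sqrt{qn^k}=6\bigl(32M^5\sqrt{n}\bigr)^k.\qedhere
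\]
\end{proof}

\section{Random labellings}\label{random}

We now look for a labelling in which a bounded number of labels can never cancel almost completely. The next definition describes what remains of a van Kampen diagram when one looks at a small part of it.

\begin{definition}\label{config}
Fix a labelling. A \emph{configuration of size} $a\geq1$ consists of the following.
\begin{enumerate}
\item A set of $a$ \emph{sides}. Each side is a copy of an edge of $L$, identified with $[0,k]$ using the orientation of that edge. Several sides may lie over the same edge.
\item A partial pairing of the ends of the sides. Paired ends lie over the same vertex of $L$ and belong to copies of different edges. Unpaired ends are called \emph{free}.
\item A subdivision of the sides into finitely many, possibly degenerate, intervals with integer endpoints, a partial pairing of these intervals, and an integer \emph{tolerance} $\ell_I\geq W$ for each interval $I$. Paired intervals have equal tolerances.
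\end{enumerate}
Write $\bar{x}_I$ for the element of $\Gamma$ determined by $I$ and the label of the underlying edge. We require that
\begin{enumerate}
\item[(a)] if $I$ and $J$ are paired, then their images in $L$ have disjoint interiors, and $\bar{x}_Is\bar{x}_J^{\pm1}s'=1$ for some choice of sign and some $s,s'\in B(\ell_I)$;
\item[(b)] if $I$ is unpaired, then either $\bar{x}_I\in B(\ell_I)$, or $\bar{x}_I^{-1}s\bar{x}_I=s'$ for some $s,s'\in B(\ell_I)\setminus\{1\}$.
\end{enumerate}
The \emph{cost} of the configuration is $k\phi+\sum_I\ell_I$, where $\phi$ is the number of free ends.
\end{definition}

\begin{proposition}\label{local}
Let $r\geq1$. For all sufficiently large $k$ there is a labelling for which every configuration of size $a\leq r$ has cost at least $ka^{2/3}/(4h)$.
\end{proposition}

\begin{proof}
Suppose that, for infinitely many $k$, every labelling has a configuration of size $a\leq r$ and smaller cost. Choose a labelling uniformly at random. In this proof $o(k)$ may depend on $r$.

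Let $G$ be the subgraph of $L$ covered by the sides of a configuration, regarded as an abstract oriented graph with an alphabet attached to each component. The \emph{type} of the configuration records $G$, the edge of $G$ under each side, the data (2) and (3), the signs in (a) and the alternatives in (b). It does not record the embedding of $G$ in $L$ or the elements $s,s'$. The configurations under consideration have at most $rk^{3/4}$ intervals, with tolerances at most $rk$, so they have $\exp(o(k))$ types. Hence one type occurs with probability at least $\exp(-o(k))$.

Condition on this event and select a configuration of this type by some fixed rule. For each \emph{position} $p=(e,i)$, where $e$ is an edge of $G$ and $1\leq i\leq k$, let $X_p$ be the $i$-th letter of the label of $e$. We will estimate the entropy of these random variables from both sides.

Let $m_e$ be the number of sides over $e$, and $n_e$ the size of its alphabet. Put
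\[
w_e=m_e^{2/3},\qquad\nu_e=\tfrac12\log n_e,\qquad\gamma=5\log(2M).
\]
Then $\gamma<\nu_e\leq h/2$. Since $\nu_e$ is constant on components of $G$, we may also write $\nu_v$ for a vertex $v$. Order the edges of $G$ so that $m_e$ is non-increasing, order the positions lexicographically, and define
\[
\delta_p=\log n_e-H\bigl(X_p\mid(X_{p'})_{p'<p}\bigr)\quad\text{for }p=(e,i),\qquad\delta(P)=\sum_{p\in P}\delta_p.
\]
We identify an edge or a subgraph with its set of positions. Likewise, an interval $[i,j]$ over $e$ gives the positions $(e,i+1),\dotsc,(e,j)$.

\emph{Upper bound.} Let $G_t$ be the subgraph formed by the edges with $w_e>t$. We have $\log q=2k\gamma$ and $\log(2D)\leq k(\nu-\gamma)+1$, where $\nu=\frac12\log n$. A component of $G_t$ with $j$ vertices therefore has at most
\[
q(2D)^j\leq\exp\bigl(k\nu j-k\gamma(j-2)+j\bigr)
\]
embeddings in $L$ respecting the alphabet. Before conditioning, the probability that at most $r$ given edges carry given labels is at most $\prod_e(n_e^k/2-r)^{-1}\leq\prod_e3n_e^{-k}$. Summing over the embeddings of $G_t$, and dividing by the probability of the conditioning event, bounds the probability of any single value of $(X_p)_{p\in G_t}$. This gives a lower bound for its entropy. As $G_t$ is an initial segment of the order, the chain rule yields
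\[
\delta(G_t)\leq k\sum_{\text{components}}\bigl(\nu j-\gamma(j-2)\bigr)+o(k).
\]
In each component, $j-2$ is at least a third of the number of vertices of degree at least $2$. Let $w_1(v)\geq w_2(v)\geq\dotsb$ be the weights of the edges of $G$ at $v$, followed by zeros. Integrating over $t$ we get
\begin{equation}\label{integrated}
\sum_ew_e\delta(e)\leq k\sum_v\Bigl(\nu_vw_1(v)-\frac{\gamma}{3}w_2(v)\Bigr)+o(k).
\end{equation}

Fix $v$, put $S=\sum_iw_i(v)$, and let $\phi_v$ be the number of free ends over $v$. By Definition \ref{config}(2),
\[
w_1^{3/2}\leq\sum_{i\geq2}w_i^{3/2}+\phi_v\leq w_2^{1/2}(S-w_1)+\phi_v.
\]
Consequently
\[
w_1\leq w_2^{1/3}(S-w_1)^{2/3}+\phi_v\leq\tfrac13w_2+\tfrac23(S-w_1)+\phi_v,
\]
and so $w_1\leq\frac15w_2+\frac25S+\phi_v$. Since $w_2\leq S/2$ and $\gamma<\nu_v$, it follows that
\[
\nu_vw_1-\frac{\gamma}{3}w_2\leq\frac{\nu_v-\gamma}{5}w_2+\frac25\nu_vS+\nu_v\phi_v\leq\Bigl(\nu_v-\frac{\gamma}{5}\Bigr)\frac{S}{2}+h\phi_v.
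\]
Each edge has two endpoints, so \eqref{integrated} gives
\begin{equation}\label{upper}
\sum_ew_e\delta(e)\leq k\sum_ew_e\bigl(\nu_e-\log(2M)\bigr)+hk\phi+o(k).
\end{equation}

\emph{Lower bound.} Conditioning does not increase entropy, which gives the following principle. Suppose that all positions of a set $P'$, possibly empty, precede all positions of a set $P$. If, for each value of $(X_p)_{p\in P'}$, the family $(X_p)_{p\in P}$ is confined to a proportion at most $\exp(-t)$ of all choices of letters, then $\delta(P)\geq t$.

For an interval $I=[i,j]$ over $e$ put $\beta(I)=(j-i)(\nu_e-\log M)$. Let $\mu_I\in\CC[\Gamma]$ be the law of $\bar{x}_I$ when the letters are independent and uniform. By \eqref{alphabet} we have $\|\mu_I\|_{\min}\leq\exp(-\beta(I))$. The quasi-regular representation associated with a cyclic subgroup is weakly contained in $\lambda$. Hence $\mu_I$ gives mass at most $\exp(-\beta(I))$ to every coset of a cyclic subgroup, and in particular to every point. By (P1), the solutions $y$ of $y^{-1}sy=s'$ lie in one such coset when $s\neq1$. Counting the choices of $s$ and $s'$, we conclude that
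\begin{equation}\label{single}
\delta(I)\geq\beta(I)-2h\ell_I
\end{equation}
for every unpaired interval $I$. Conditioning on the letters of the partner shows that \eqref{single} also holds if $I$ is paired with an interval over an earlier edge.

For a pair $I,J$ and given $s,s'$, the proportion of choices of letters satisfying the equation in (a) is a coefficient of $\mu_Is\mu_Js'$ or of $\mu_Is\mu_J^*s'$. Here we use that $I$ and $J$ have no position in common. Thus
\begin{equation}\label{double}
\delta(I)+\delta(J)\geq\beta(I)+\beta(J)-2h\ell_I.
\end{equation}
Put $\omega_I=m_e^{-1/3}\leq1$ for $I$ over $e$. Name the members of a pair so that the edge of $J$ is not later than that of $I$; then $\omega_I\geq\omega_J$, with equality if the edges coincide. Adding $\omega_J$ times \eqref{double} and $\omega_I-\omega_J$ times \eqref{single} gives
\[
\omega_I\delta(I)+\omega_J\delta(J)\geq\omega_I\beta(I)+\omega_J\beta(J)-2h\ell_I.
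\]
Now sum over all pairs and all unpaired intervals. Each position of $e$ is covered $m_e$ times, so
\begin{equation}\label{lower}
\sum_ew_e\delta(e)=\sum_I\omega_I\delta(I)\geq k\sum_ew_e(\nu_e-\log M)-2h\sum_I\ell_I.
\end{equation}

Finally $\sum_ew_e\geq a^{2/3}$. Comparing \eqref{upper} with \eqref{lower} we find
\[
ka^{2/3}\log2\leq2h\Bigl(k\phi+\sum_I\ell_I\Bigr)+o(k)\leq\tfrac12ka^{2/3}+o(k),
\]
which is false for large $k$.
\end{proof}

\section{Polygons in hyperbolic groups}\label{polygons}

The lemma of this section is a variant of Ol'shanskii's results on hyperbolic polygons (\cite{Ols}). The point is that the error is linear in the number of sides.

A \emph{path} in $\Gamma$ is a finite sequence $p(0),p(1),\dotsc$ whose consecutive terms are at distance at most $1$. The \emph{displacement} of a time interval $[i,j]$ is the distance between $p(i)$ and $p(j)$. A \emph{ladder} between two intervals $I=[i_0,i_T]$ and $J=[j_T,j_0]$ consists of times
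\[
i_0\leq i_1\leq\dots\leq i_T,\qquad j_0\geq j_1\geq\dots\geq j_T
\]
such that the distances from $p(i_t)$ to $p(j_t)$, from $p(i_t)$ to $p(i_{t+1})$ and from $p(j_t)$ to $p(j_{t+1})$ are all at most $W$. The pairs $(i_t,j_t)$ are its \emph{rungs}.

\begin{lemma}\label{polygon}
The following holds for all sufficiently large $k$ and all $N$. Suppose that a closed path in $\Gamma$ consists of $N$ pieces, each of which is geodesic or has at most $k$ steps. Then the pieces can be subdivided into at most $9N$ intervals, and some of these can be paired, so that
\begin{enumerate}
\item paired intervals lie in different pieces and are joined by a ladder,
\item no two pairs interlace in the cyclic order,
\item the total displacement of the unpaired intervals is at most $NW$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi\colon\Gamma\to\HH^d$ be given by (P4). Consider one piece, and let $\xi$ be the geodesic segment joining the images of its endpoints. If $\xi$ is a point, we leave the piece unpaired; its displacement is $O(1)$. Otherwise call a time $i$ in the piece \emph{good} if $\psi(p(i))$ is within $\log k$ of $\xi$.

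The nearest point projections to $\xi$ at two consecutive good times are $O(1)$ apart. Indeed, in a geodesic piece all times are good, by stability of quasi-geodesics. In any other piece, an excursion between good times gives a broken geodesic of length $O(k)$ at distance at least $\log k-O(1)$ from $\xi$, and at distance $R$ the projection contracts lengths by a factor of at least $\cosh R$. For $z\in\xi$ let $\tau(z)$ be the first good time whose projection does not precede $z$, except that $\tau$ sends the terminal point of $\xi$ to the last time of the piece. Then $\tau$ is non-decreasing, preserves endpoints, and
\begin{equation}\label{tau}
\operatorname{dist}\bigl(z,\psi(p(\tau(z)))\bigr)=O(\log k).
\end{equation}

Apply (P5) to the closed curve formed by the segments $\xi$. Since the map is $1$-Lipschitz, each $\xi$ corresponds to a straight segment of $\partial V$. So $V$ is a convex polygon of area at most $\pi N$. Suppose first that it has non-empty interior. For all but finitely many $z\in\partial V$, the largest disc in $V$ containing $z$ meets $\partial V$ in exactly one more point $z'$, which lies on another segment. A point on the radius to $z$, other than the centre, has $z$ as its unique nearest boundary point. Hence such radii of different discs are disjoint. It follows that the points $z$ for which the radius exceeds $1$ form a set of length at most $\pi N$. For each remaining $z$ we \emph{link} $z$ to $z'$ by the two radii. The links are disjoint and have length at most $2$. If $V$ has empty interior, its boundary curve runs through a segment twice, and we link the two passages through each point.

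For any two segments of $\partial V$ joined by a link, take the smallest closed subsegments containing the ends of all links between them. Because links do not cross, these subsegments have disjoint interiors and the resulting pairs do not interlace. There are at most $2N$ pairs, since they are the edges of a simple outerplanar graph on at most $N$ vertices. The rest of $\partial V$ consists of at most $5N$ subsegments of total length at most $\pi N$.

In each pair, the initial point of either subsegment is within $2$ of the terminal point of the other. Traverse them at constant speeds in opposite directions. By convexity of the distance, corresponding points stay within $2$ of each other. Choose corresponding points at spacing at most $1$ and apply $\tau$. By \eqref{tau} this gives a ladder, as $O(\log k)\leq W$ for large $k$. The unpaired intervals have total displacement $O(N\log k)\leq NW$.
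\end{proof}

\section{Diagrams and hyperbolicity of the quotient}\label{diagrams}

Let $Z$ be a finite aspherical $2$-complex with a base vertex and fundamental group $\Gamma$. Given a labelling, subdivide each edge of $L$ into $k$ segments. Let $\theta\colon L\to Z$ be a cellular map which sends the $i$-th segment of an edge labelled $x$ to a based loop representing $x_i^{(-1)^i}$. Attach to $Z$, along $\theta$, the cone over each component of $L$. The result is a finite $2$-complex $Y$ with fundamental group $\Gamma'$.

A \emph{diagram} is a compact connected subsurface $\Sigma$ of the oriented $2$-sphere together with a map $\Phi\colon\Sigma\to Z$. On each boundary circle, with at most one exception, $\Phi$ must be the composition of $\theta$ with a specified closed edge path in $L$. These circles are the \emph{holes}, their arcs corresponding to edges of $L$ are the \emph{sides}, and the number of sides is the \emph{area}. If there is no exceptional circle, the diagram is \emph{spherical}; capping the holes in the cones then gives a map $S^2\to Y$. Otherwise the exceptional, or \emph{outer}, circle must read a geodesic word for an element $w\in\Gamma$, and we speak of a diagram \emph{for} $w$. Such a diagram exists if and only if $w$ is trivial in $\Gamma'$.

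\begin{definition}
A diagram is \emph{tight} if
\begin{enumerate}
\item[(T1)] the path of each hole has positive length and is cyclically reduced,
\item[(T2)] no embedded arc which is mapped to a null-homotopic loop joins the midpoints of two sides traversing the same edge of $L$ in opposite directions,
\item[(T3)] no simple closed curve separating two holes represents an element of $B(W^2)$.
\end{enumerate}
A \emph{web} is a finite graph $T$ embedded in $\Sigma$ such that $T\cup\partial\Sigma$ is connected, $T$ meets $\partial\Sigma$ only in vertices which are subdivision points of $\partial\Sigma$, and $\Phi$ maps all vertices to the base point. Its \emph{length} is the sum of the lengths of the elements of $\Gamma$ represented by its edges.
\end{definition}

With $C_0$ as in (P6), fix $r$ so large that
\begin{equation}\label{choice}
\frac{C_0}{\sqrt{r}}\leq\frac12\quad\text{and}\quad\frac{3C_0}{\sqrt{r}}\leq2c,\qquad\text{where }c=\frac{1}{32hr^{1/3}}.
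\end{equation}
For the rest of this section the labelling is one given by Proposition \ref{local} for this $r$.

\begin{proposition}\label{tight}
For all sufficiently large $k$ the following holds. If $w$ has a tight diagram of area $A\geq1$, then $|w|\geq ckA$, and $w$ has a diagram of area $A$ with a web of length $O(AW)$.
\end{proposition}

\begin{proof}
Among all tight diagrams of area $A$ for elements $w'\in\{w\}\cup B(W^2)$, and all webs in them, choose a diagram and a web $T$ of least length. We will show that $T$ has length $O(AW)$ and that $|w'|\geq ckA$. As $ck>W^2$ for large $k$, this forces $w'=w$.

\emph{Step 1: cutting along the web.} Delete superfluous edges of $T$ and erase interior vertices of degree $2$. Collapsing each of the at most $A+1$ boundary circles now turns $T\cup\partial\Sigma$ into a tree whose other vertices have degree at least $3$. So $T$ has at most $2A$ edges. After a homotopy of $\Phi$, each edge reads a geodesic word. Cutting along $T$ gives a disc $P$, whose boundary reads a closed path in $\Gamma$. This path consists of at most $10A$ pieces: two copies of each edge of $T$, parts of the outer circle, and parts of sides. Apply Lemma \ref{polygon} to it.

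\emph{Step 2: the web is short.} Suppose that a ladder joins an interval $I$ of length more than $100W$, on a copy of an edge $b$ of $T$, to an interval $J$. Choose rungs $(i_t,j_t)$ and $(i_{t'},j_{t'})$ such that $i_t$ is at least $20W$ away from the ends of $b$ and $2W<i_{t'}-i_t\leq3W$. Realize them by arcs in $P$ with disjoint interiors. Let $b_0\subset b$ be the arc between $i_t$ and $i_{t'}$, and let $b_1\subset\Sigma$ be the image of the part of $J$ between $j_t$ and $j_{t'}$. If $b_0$ and $b_1$ are disjoint, remove the interior of $b_0$ from $T$ and add the two rungs. The ends of $b_0$ remain connected through $b_1$, so we obtain a shorter web, which is impossible.

Thus $J$ lies on the other copy of $b$, and $b_1$ meets $b_0$. Since $b_1$ has length at most $5W$, the points $i_t$ and $j_t$ are at most $8W$ apart on $b$. An arc in $P$ joining the two copies of the point $i_t$ therefore represents an element of length at most $9W\leq W^2$. In $\Sigma$ it is a simple closed curve which crosses $b$ once and otherwise avoids $T\cup\partial\Sigma$, so it has boundary circles on both sides. By (T3), one side contains only the outer circle. Discard that side and homotope $\Phi$ so that the curve reads a geodesic word. This gives a tight diagram of area $A$ for an element of $B(W^2)$, with a shorter web. This is again impossible.

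So all paired intervals on $T$ have length at most $100W$, and Lemma \ref{polygon} shows that $T$ has length $O(AW)$.

\emph{Step 3: a configuration.} We make the $A$ sides of the diagram into a configuration. Pair the ends which meet along a hole. By (T1) this is allowed, and there are no free ends. Subdivide the sides as in Step 1. An interval which is not joined by a ladder to an interval of a side is left unpaired, with tolerance equal to its displacement plus $W$. By Lemma \ref{polygon} and Step 2, these tolerances add up to at most $|w'|+O(AW)$. Two intervals joined by a ladder and lying over different edges of $L$ are paired, with tolerance $W$.

There remain the ladders between two intervals over the same edge $e$, with label $x$. The corresponding parts of the closed path are parts of translates $i\mapsto g\,x[i]$ and $j\mapsto g'x[j]$. From now on we write the rungs $(i_t,j_t)$ in the coordinate $[0,k]$ of $e$. Divide $\{0,\dotsc,k\}$ into consecutive blocks of $W^2$ integers, the last one being shorter, and call a rung \emph{close} if $i_t$ and $j_t$ lie in the same block. If there are close rungs, consider the portion of the ladder between the first and the last of them. Its two intervals can be left unpaired with tolerance $2W^2$, for the following reason.
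\begin{itemize}
\item If the two sides traverse $e$ in the same direction, then $i_t$ and $j_t$ move in opposite directions. Both intervals therefore have length at most $2W^2$.
\item If they traverse $e$ in opposite directions, then $g\neq g'$. Otherwise an arc in $P$ joining the two pieces, with its ends slid to the midpoints of the sides, would violate (T2). So the elements $s_i=x[i]^{-1}g^{-1}g'x[i]$ are non-trivial. They satisfy $\bar{x}_{[i,j]}^{-1}s_i\bar{x}_{[i,j]}=s_j$, and $|s_i|\leq W+W^2$ whenever $i$ is either coordinate of a close rung. This is the second alternative in Definition \ref{config}(b).
\end{itemize}
Cut the rest of the ladder at the rungs $t$ and $t+1$ whenever one of the coordinates changes its block between them. This produces $O(W^2)$ smaller ladders. If one of these is a single step, leave its intervals unpaired with tolerance $W$. Otherwise each of its intervals stays in one block, and the two blocks differ because not all of its rungs are close. We then pair the two intervals with tolerance $W$.

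The resulting configuration has $O(AW^2)$ intervals and cost at most $|w'|+O(AW^3)$. All its paired intervals have tolerance $W$.

\emph{Step 4: separation.} Form a graph whose vertices are the sides, two sides being adjacent if they are consecutive on a hole or joined by a ladder. By Lemma \ref{polygon}(2) the ladders can be represented by disjoint arcs in $P$, so this graph is planar. Delete at most $C_0A/\sqrt{r}$ sides as in (P6). Ends which lose their partner become free. An interval which loses its partner $J$ becomes unpaired, with tolerance equal to the length of $J$ plus $2W$. The cost grows by at most $3k$ for each deleted side, plus $O(AW^3)$ in total.

Each remaining component is a configuration of some size $a\leq r$. By Proposition \ref{local} its cost is at least $ka/(4hr^{1/3})=8cka$. At least $A/2$ sides remain, so \eqref{choice} gives
\[
4ckA\leq|w'|+O(AW^3)+2ckA.
\]
Since $k=W^4$, we obtain $|w'|\geq ckA$ for all $k$ beyond a bound independent of $A$.
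\end{proof}

\begin{theorem}\label{quotient}
For all sufficiently large $k$, the group $\Gamma'$ is admissible and every non-trivial element of the kernel of $\Gamma\to\Gamma'$ has length at least $ck$.
\end{theorem}

\begin{proof}
We first describe how to simplify a diagram. Backtracking in a hole can be removed by a homotopy, which lowers the area, and a hole of length zero can be filled in. Suppose that an arc violates (T2). Make $\Phi$ constant on it and cut along it. The halves of the two sides recombine into backtracks and can be removed. If the arc joined different holes, we get one diagram of smaller area. If it joined a hole to itself, we get two diagrams, each of smaller area. An outer circle is not affected. In the spherical case, because the cones are contractible, the original map $S^2\to Y$ is null-homotopic if the new ones are.

For $w$ in the kernel let $A(w)$ be the least area of a diagram for $w$. Note that $A(w)=0$ only for $w=1$. We claim that a diagram of least area $A(w)\geq1$, with its holes of length zero filled in, is tight. By Proposition \ref{tight} this implies
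\begin{equation}\label{isop}
|w|\geq ckA(w).
\end{equation}
We use induction on $A(w)$. Conditions (T1) and (T2) hold by the previous paragraph. A curve violating (T3) bounds, on the side away from the outer circle, a diagram for some $g\in B(W^2)$ whose area is positive and less than $A(w)$. By induction \eqref{isop} holds for $g$, and $W^2<ck$ forces $g=1$. That part of the diagram can then be replaced by a disc mapped to $Z$, contrary to minimality. This proves the claim and the assertion about the kernel.

Next we show that $\pi_2(Y)=0$. Put a map $S^2\to Y$ in general position with respect to the middle levels of the cones, so that their preimage is a finite union of disjoint circles. Cut along these circles and cap all parts in the cones. Each resulting sphere either maps through a cone or comes from a spherical diagram, and the original map is null-homotopic if they all are. So if $\pi_2(Y)\neq0$, there is a spherical diagram which is not null-homotopic. Take one of least area, without holes of length zero. Its area is positive because $Z$ is aspherical, and it satisfies (T1) and (T2) by the first paragraph. A curve violating (T3) would represent an element of the kernel of length less than $ck$. It would thus be null-homotopic in $Z$ and would split the diagram into two spherical diagrams of smaller area, which is impossible. So the diagram is tight. Removing a small disc gives a tight diagram of positive area for $1$, contradicting Proposition \ref{tight}. Hence the $2$-complex $Y$ is aspherical.

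Finally, present $\Gamma'$ by adding to a finite presentation of $\Gamma$ the words read on the triangles of $L$. Consider a word of length $l$ which is trivial in $\Gamma'$, and let $w$ be its value in $\Gamma$. It can be changed into a geodesic word using $O(l)$ relators of $\Gamma$. If $w\neq1$, take the diagram of area $A(w)$ and the web given by Proposition \ref{tight}. Its holes can be filled with at most $A(w)$ triangles. The disc obtained by cutting along the web has perimeter $|w|+O(kA(w))$, which is $O(l)$ by \eqref{isop}, so it can be filled with $O(l)$ relators of $\Gamma$. By (P1), $\Gamma'$ is hyperbolic.
\end{proof}

\section{Comparison of the maximal and minimal norms}\label{approx}

We now pass from signed sums to arbitrary elements of the augmentation ideal. Polynomial losses are removed by taking high powers, as in \cite{CHH}.

\begin{theorem}\label{step}
Let $\Gamma$ be an admissible group, $F\subset\Gamma$ a finite set and $\eta>0$. Let $a_1,\dotsc,a_s\in\CC[\Gamma]$ satisfy $\eps(a_i)=0$. Then there is an admissible quotient $\Gamma'$ of $\Gamma$ such that the quotient map is injective on $F$ and
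\[
\|a_i\|_{\max,\Gamma'}<\|a_i\|_{\min,\Gamma}+\eta,\qquad i=1,\dotsc,s.
\]
\end{theorem}

\begin{proof}
Fix a word metric on $\Gamma$, and $R$ such that all $a_i^*a_i$ are supported in the ball of radius $R$. For $m\geq1$ let $E$ be the ball of radius $mR$, and put $N=|E|$. By (P2) there is an integer $M\geq1$, bounded by a polynomial in $m$, such that $\|b\|_{\min}\leq M\|b\|_2$ for all $b$ supported in $E$. Put $C=64M^5$.

Take as alphabets all pairs $(U,\sigma)$ with $U\subset E$, $\sum_u\sigma(u)=0$ and $|U|>(2M)^{10}$. Proposition \ref{squares} and Theorem \ref{quotient}, with $k$ large, give an admissible quotient $\Gamma'$ in which $F$ embeds and
\begin{equation}\label{flat}
\Bigl\|\sum_{u\in U}\sigma(u)u\Bigr\|_{\max,\Gamma'}\leq C\sqrt{|U|}
\end{equation}
for all these pairs. (If there are none, take $\Gamma'=\Gamma$.) For $|U|\leq(2M)^{10}$, inequality \eqref{flat} follows from the triangle inequality.

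Let $\ph$ be a state on $\cst(\Gamma')$, regarded as a function on $\Gamma$. List the values of its real part on $E$ as $y_1\geq\dots\geq y_N$, and let $y_*$ be a median. For $j\leq N/2$ apply \eqref{flat} with sign $+1$ on the first $j$ points and $-1$ on the last $j$ points. This gives $j(y_j-y_{N+1-j})\leq C\sqrt{2j}$, whence
\[
\sum_{j=1}^N(y_j-y_*)^2\leq\sum_{j\leq N/2}(y_j-y_{N+1-j})^2\leq2C^2(1+\log N).
\]
The same holds for the imaginary part. So $\ph$ is within $2C\sqrt{1+\log N}$ of a constant function in $\ell^2(E)$. The element $b=(a_i^*a_i)^m$ is supported in $E$ and its coefficients sum to zero. Therefore $\ph(b)\leq2C\sqrt{1+\log N}\,\|b\|_2$. Taking the supremum over $\ph$ and using $\|b\|_2\leq\|b\|_{\min,\Gamma}$, we get
\[
\|a_i\|_{\max,\Gamma'}\leq\bigl(128M^5\sqrt{1+\log N}\bigr)^{1/(2m)}\|a_i\|_{\min,\Gamma}.
\]
Both $M$ and $\log N$ grow at most polynomially in $m$, so it suffices to choose $m$ large at the outset.
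\end{proof}

\section{Quantum groups with few quantum group norms}\label{norms}

Recall from (P7) that there are groups satisfying the hypothesis of the following theorem.

\begin{theorem}\label{main}
Let $\Gamma_0$ be a non-trivial admissible group with property $(\mathrm{T})$. Then $\Gamma_0$ has continuum many pairwise non-isomorphic infinite torsion-free quotients $\Gamma$ such that
\[
\lambda\oplus\eps\colon\cst(\Gamma)\longrightarrow\cred(\Gamma)\oplus\CC
\]
is an isomorphism and $\cred(\Gamma)$ is simple.
\end{theorem}

\begin{proof}
Identify the quotients of $\Gamma_0$ with their kernels, which form a compact subset of $\{0,1\}^{\Gamma_0}$. Let $\mathcal{X}$ be the closure of the set of non-trivial admissible quotients. Being torsion-free is a closed condition, and so is being non-trivial, because $\Gamma_0$ is finitely generated. Every group in $\mathcal{X}$ is therefore infinite. Having property $(\mathrm{T})$, it is non-amenable.

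Let $a\in\CC[\Gamma_0]$. The function $\Gamma\mapsto\|a\|_{\min,\Gamma}$ is lower semicontinuous, since it is the supremum of the ratios $\|ab\|_2/\|b\|_2$ and $\ell^2$-norms are locally constant. The function $\Gamma\mapsto\|a\|_{\max,\Gamma}$ is upper semicontinuous: if $\Gamma_j\to\Gamma$, then a weak${}^*$ cluster point of states of $\cst(\Gamma_0)$ factoring through $\cst(\Gamma_j)$ factors through $\cst(\Gamma)$.

Let $\mu\in\CC[\Gamma_0]$ be the average of a finite symmetric generating set. Consider the following countably many conditions on $\Gamma\in\mathcal{X}$, where $n$ ranges over the positive integers.
\begin{enumerate}
\item For $a\in\CC[\Gamma_0]$ with coefficients in $\mathbb{Q}[i]$ and $\eps(a)=0$: the inequality $\|a\|_{\max,\Gamma}<\|a\|_{\min,\Gamma}+\frac1n$ holds.
\item For a finite set $F\subset\Gamma_0$: there are $m\geq1$ and $y_1,\dotsc,y_m\in\Gamma_0$ such that
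\[
\Bigl\|\Bigl(\frac1m\sum_{i=1}^my_igy_i^{-1}\Bigr)(1-\mu)\Bigr\|_{\max,\Gamma}<\frac1n
\]
for every $g\in F$ which is non-trivial in $\Gamma$.
\end{enumerate}
Each condition defines an open set, by semicontinuity. Each of these sets is also dense. Indeed, Theorem \ref{step} produces admissible quotients arbitrarily close to any given admissible group in $\mathcal{X}$. They can be made to satisfy (1) by lower semicontinuity of the minimal norm, and to satisfy (2) by (P3), since $\eps(1-\mu)=0$. By Baire's theorem, the groups satisfying all the conditions form a dense $G_\delta$ subset $\mathcal{X}_0$ of $\mathcal{X}$.

Let $\Gamma\in\mathcal{X}_0$. By (1), $\lambda$ is isometric on the ideal $\ker\eps$ of $\cst(\Gamma)$, so $\lambda\oplus\eps$ is injective. It is surjective because $\Gamma$ is non-amenable, so that $\eps$ does not vanish on $\ker\lambda$. Non-amenability also makes $\lambda(1-\mu)$ invertible. Hence (2) shows that for each $x\in\cred(\Gamma)$ the closed convex hull of the unitary conjugates of $x$ contains $\operatorname{tr}(x)1$, where $\operatorname{tr}$ is the canonical trace. As in Powers' argument \cite{Po}, faithfulness of the trace now implies that $\cred(\Gamma)$ is simple.

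It remains to count the groups. By (P1), an admissible group in $\mathcal{X}$ has a non-abelian free subgroup, which has infinite index by property $(\mathrm{T})$. The associated quasi-regular representation has no non-zero invariant vectors and is not weakly contained in $\lambda$ (cf.~\cite[Lemma 9.8]{KS}). Such a group is therefore not in $\mathcal{X}_0$. So $\mathcal{X}$ has two disjoint dense subsets, and hence no isolated points. It follows that $\mathcal{X}_0$ has the cardinality of the continuum. Each isomorphism class occurs in it only countably often, because $\Gamma_0$ is finitely generated.
\end{proof}

\begin{corollary}\label{two}
Let $\Gamma$ be one of the groups provided by Theorem \ref{main}. Then
\begin{enumerate}
\item $\CC[\Gamma]$ has exactly two \cst-norms,
\item every representation of $\Gamma$ without non-zero invariant vectors is weakly equivalent to $\lambda$,
\item $\Gamma$ is simple and all its proper subgroups are amenable,
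\item for $\hGG=\Gamma$ we have $\GGmin=\GG_\Pi\neq\widetilde{\GG_\Pi}=\GGmax$.
\end{enumerate}
\end{corollary}

\begin{proof}
The only non-zero proper quotients of $\cst(\Gamma)$ are $\cred(\Gamma)$ and $\CC$, which gives (1). The projection $p$ spanning $\ker\lambda$ satisfies $gp=p$ for all $g\in\Gamma$. It therefore vanishes in any representation without non-zero invariant vectors, and (2) follows.

The algebra $\cred(\Gamma)$ is simple and infinite dimensional, so $\eps$ is the only finite dimensional irreducible representation of $\Gamma$. This gives (4). It also shows that a proper subgroup $\Lambda$ has infinite index. By (2), $\ell^2(\Gamma/\Lambda)$ is then weakly equivalent to $\lambda$. Hence $\Lambda$ is amenable, and it is trivial if it is normal.
\end{proof}

We finish with a family of compact quantum groups for which all quantum group norms can be written down. Let $\Gamma$ be as above and let $K$ be a finite group. Let $\GG$ be the product of the compact dual of $\Gamma$ with $K$, so that $\Pol(\GG)=\CC[\Gamma]\otimes\C(K)$. If $K$ is not abelian, this Hopf algebra is neither commutative nor cocommutative. We view its elements as functions $a\colon K\to\CC[\Gamma]$, and for $S\subset K$ we put
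\[
\|a\|_S=\max\Bigl(\bigl\{\|a(y)\|_{\min}:y\in K\bigr\}\cup\bigl\{|\eps(a(y))|:y\in S\bigr\}\Bigr).
\]

\begin{theorem}\label{lattice}
The discrete quantum group $\hGG$ is infinite and has property $(\mathrm{T})$, and $\GG_\Pi=\GGmin$. The quantum group norms on $\Pol(\GG)$ are exactly the norms $\|\cdot\|_S$ where $S$ is empty or a subgroup of $K$, and these are pairwise distinct. The exotic ones correspond to the proper subgroups of $K$. In particular, for $K=\mathbb{Z}/2^n\mathbb{Z}$ with $n\geq0$ there are exactly $n$ exotic quantum group norms.
\end{theorem}

\begin{proof}
The algebra $\C(\GGmax)$ is a direct sum of $|K|$ copies of $\cred(\Gamma)\oplus\CC$. The counit is the projection onto one of the scalar summands, so $\hGG$ has property $(\mathrm{T})$ by the minimal projection criterion \cite[Proposition 6.1]{KS}. The infinite dimensional irreducible representations are precisely the irreducible representations of the copies of $\cred(\Gamma)$. Hence $\GG_\Pi=\GGmin$.

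By Corollary \ref{two}(1), the map $S\mapsto\|\cdot\|_S$ is a bijection from the subsets of $K$ onto the set of all \cst-norms on $\Pol(\GG)$. The empty set gives the minimal norm and $K$ gives the maximal one. Put $\lambda_y(a)=\lambda(a(y))$ and $\eps_y(a)=\eps(a(y))$. Then $\|\cdot\|_S$ is the norm defined by
\[
\pi_S=\bigoplus_{y\in K}\lambda_y\oplus\bigoplus_{y\in S}\eps_y.
\]
It is a quantum group norm if and only if $(\pi_S\otimes\pi_S)\circ\Delta$ is weakly contained in $\pi_S$. By Fell absorption, the tensor product of two summands at least one of which is some $\lambda_y$ is a multiple of some $\lambda_z$. The tensor product of $\eps_y$ and $\eps_z$ is $\eps_{yz}$, which is weakly contained in $\pi_S$ exactly when $yz\in S$. So the condition is that $S$ be closed under multiplication, which for finite $K$ means that $S$ is empty or a subgroup.
\end{proof}

\begin{remark}
The groups in $\mathcal{X}_0$ are not finitely presented, since a finitely presented simple group would be an isolated point of $\mathcal{X}$. We do not know whether a finitely presented non-amenable group can fail to have an exotic \cst-completion.
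\end{remark}

\begin{thebibliography}{99}

\bibitem{BMT} E.~B\'edos, G.J.~Murphy and L.~Tuset, Co-amenability of compact quantum groups, \emph{J. Geom. Phys.} \textbf{40} (2001), 130--153.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property $(\mathrm{T})$}, Cambridge University Press, 2008.

\bibitem{BS} M.~Bonk and O.~Schramm, Embeddings of Gromov hyperbolic spaces, \emph{Geom. Funct. Anal.} \textbf{10} (2000), 266--306.

\bibitem{BR} M.~Brannan and Z.-J.~Ruan, $L_p$-representations of discrete quantum groups, \emph{J. Reine Angew. Math.} \textbf{732} (2017), 165--210.

\bibitem{BH} M.R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BG} N.P.~Brown and E.P.~Guentner, New \cst-completions of discrete groups and related spaces, \emph{Bull. Lond. Math. Soc.} \textbf{45} (2013), 1181--1193.

\bibitem{Ch} C.~Champetier, L'espace des groupes de type fini, \emph{Topology} \textbf{39} (2000), 657--680.

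\bibitem{CGFS} F.R.K.~Chung, R.L.~Graham, P.~Frankl and J.B.~Shearer, Some intersection theorems for ordered sets and graphs, \emph{J. Combin. Theory Ser. A} \textbf{43} (1986), 23--37.

\bibitem{CHH} M.~Cowling, U.~Haagerup and R.~Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} \textbf{387} (1988), 97--110.

\bibitem{EQ} S.~Echterhoff and J.~Quigg, Induced coactions of discrete groups on \cst-algebras, \emph{Canad. J. Math.} \textbf{51} (1999), 745--770.

\bibitem{GM} M.~Gerasimova and N.~Monod, A family of exotic group \cst-algebras, arXiv:2305.01990.

\bibitem{Gr87} M.~Gromov, Hyperbolic groups, in \emph{Essays in group theory}, Springer, 1987, 75--263.

\bibitem{Gr03} M.~Gromov, Random walk in random groups, \emph{Geom. Funct. Anal.} \textbf{13} (2003), 73--146.

\bibitem{dlH88} P.~de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{307} (1988), 771--774.

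\bibitem{dlH07} P.~de la Harpe, On simplicity of reduced \cst-algebras of groups, \emph{Bull. Lond. Math. Soc.} \textbf{39} (2007), 1--26. Numbering as in arXiv:math/0509450.

\bibitem{Jo} P.~Jolissaint, Rapidly decreasing functions in reduced \cst-algebras of groups, \emph{Trans. Amer. Math. Soc.} \textbf{317} (1990), 167--196.

\bibitem{KK} M.~Kotowski and M.~Kotowski, Random groups and property $(\mathrm{T})$: \.Zuk's theorem revisited, \emph{J. Lond. Math. Soc.} \textbf{88} (2013), 396--416.

\bibitem{KS} D.~Kyed and P.M.~So{\l}tan, Property $(\mathrm{T})$ and exotic quantum group norms, \emph{J. Noncommut. Geom.} \textbf{6} (2012), 773--800. Numbering as in arXiv:1006.4044.

\bibitem{LT} R.J.~Lipton and R.E.~Tarjan, Applications of a planar separator theorem, \emph{SIAM J. Comput.} \textbf{9} (1980), 615--627.

\bibitem{Ok} R.~Okayasu, Free group \cst-algebras associated with $\ell_p$, \emph{Internat. J. Math.} \textbf{25} (2014), 1450065.

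\bibitem{Ol04} Y.~Ollivier, Sharp phase transition theorems for hyperbolicity of random groups, \emph{Geom. Funct. Anal.} \textbf{14} (2004), 595--679.

\bibitem{Ol05} Y.~Ollivier, \emph{A January 2005 invitation to random groups}, Ensaios Matem\'aticos \textbf{10}, Sociedade Brasileira de Matem\'atica, 2005.

\bibitem{Ols} A.Yu.~Ol'shanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, \emph{Internat. J. Algebra Comput.} \textbf{3} (1993), 365--409.

\bibitem{Oz} N.~Ozawa, Noncommutative real algebraic geometry of Kazhdan's property $(\mathrm{T})$, \emph{J. Inst. Math. Jussieu} \textbf{15} (2016), 85--90.

\bibitem{Po} R.T.~Powers, Simplicity of the \cst-algebra associated with the free group on two generators, \emph{Duke Math. J.} \textbf{42} (1975), 151--156.

\bibitem{Re} Yu.G.~Reshetnyak, Non-expansive maps in a space of curvature no greater than $K$, \emph{Sibirsk. Mat. Zh.} \textbf{9} (1968), 918--927.

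\bibitem{SW} E.~Samei and M.~Wiersma, Exotic \cst-algebras of geometric groups, arXiv:1809.07007.

\bibitem{Wi} M.~Wiersma, Constructions of exotic group \cst-algebras, \emph{Illinois J. Math.} \textbf{60} (2016), 655--667.

\bibitem{Zuk} A.~\.Zuk, Property $(\mathrm{T})$ and Kazhdan constants for discrete groups, \emph{Geom. Funct. Anal.} \textbf{13} (2003), 643--670.

\end{thebibliography}

\end{document}
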